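\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\bP{\mathbb P}\def\bE{\mathbb E}
\def\cR{\mathcal R}\def\cE{\mathcal E}\def\cD{\mathcal D}\def\cH{\mathcal H}
\def\one{\mathbf 1}\def\eps{\varepsilon}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\ccp}{\overline{\operatorname{Cap}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf Sharp Downward Deviations for the Capacity\\ of the Range of a Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact logarithmic asymptotics of the probability that the capacity of the range of a simple random walk on $\Z^d$ falls below its mean. For $d\ge6$, one formula covers the Gaussian regime, the stretched exponential regime, the transition between them, and deviations proportional to the number of steps. In dimension six, where the order of decay was known only up to a logarithm, the moderate deviation constant is explicit and comes from the sharp Sobolev inequality. In dimension five we obtain the large deviation rate function, complementing the moderate deviation results of Adhikari and Park.

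\medskip
MSC 2020 \emph{subject classifications.} Primary 60F10, 60G50.
\end{abstract}

\section{Introduction}
Let $(S_n)_{n\ge0}$ be a simple random walk on $\Z^d$, $d\ge5$, with $S_0=0$. Write $\cR[k,n]=\{S_k,\dots,S_n\}$ and $\cR_n=\cR[0,n]$. The equilibrium measure and the capacity of a finite set $A$ are
\[
e_A(x)=\one_A(x)\,\bP_x(S_k\notin A\text{ for all }k\ge1),\qquad \cp(A)=\sum_x e_A(x).
\]
A bar over a random variable means that its expectation has been subtracted. Our subject is the probability that $\ccp(\cR_n)\le-\zeta$.

Jain and Orey \cite{JO} proved that $\cp(\cR_n)/n$ converges almost surely to a constant $\gamma_d>0$. For $d\ge6$, Asselah, Schapira and Sousi \cite{ASS} proved a central limit theorem, and showed that
\begin{equation}\label{var}
\operatorname{var}(\cp(\cR_n))/n\longrightarrow\sigma_d^2\in(0,\infty).
\end{equation}
In dimension five the variance has order $n\log n$ \cite{Sch}.

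Downward deviations were studied by Asselah and Schapira \cite{AS}. For $d\ge7$ and $n^{(d-2)/d}\log n\le\zeta\le\eps n$, they showed that $-\log\bP(\ccp(\cR_n)\le-\zeta)$ lies between two constant multiples of $\zeta^{(d-4)/(d-2)}$. They also obtained Gaussian asymptotics for $d\ge7$ and $\sqrt n\ll\zeta\ll n^{(d-2)/d}/\log n$. For $d=5$ they found the order $(\zeta^2/n)^{1/3}$ when $n^{5/7}\log n\le\zeta\le\eps n$. For $d=6$ their two bounds differ by a factor $\log(n/\zeta)$.

Later, following work of Adhikari and Okada \cite{AO} in dimension four, Adhikari and Park \cite{AP} computed exact constants in dimension five. They treat the Gaussian regime and the range $\sqrt n(\log n)^{3/4}\ll\zeta\ll n(\log n)^{-4}$, and they point out that $d\ge6$ requires a different method. For the volume of the Wiener sausage, the rate function for deviations of the order of the mean is due to van den Berg, Bolthausen and den Hollander \cite{BBH}. We know of no such result for the capacity. (The bibliography of \cite{Bou} lists a work in progress on the capacity of the Wiener sausage, which we have not seen.)

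\paragraph{Main results.}
For $\phi\in H^1(\R^d)$, set $\cE(\phi)=\frac1{2d}\int|\nabla\phi|^2$ and
\[
\cD(\phi)=\sup\Big\{\gamma_d\int\phi^2(2h-h^2)-\cE(h)\ :\ h\in H^1(\R^d),\ 0\le h\le1\Big\}.
\]
The rate function is
\[
I_d(x)=\inf\{\cE(\phi):\ \|\phi\|_2\le1,\ \cD(\phi)\ge x\},\qquad 0\le x<\gamma_d .
\]
Throughout, $\alpha=\frac{d-4}{d-2}$. Our first result holds at every scale above that of the central limit theorem.

\begin{theorem}\label{thm6}
Assume $d\ge6$. If $\zeta_n/\sqrt n\to\infty$ and $\limsup\zeta_n/n<\gamma_d$, then
\[
-\log\bP\big(\ccp(\cR_n)\le-\zeta_n\big)\ \sim\ \min_{0\le y\le\zeta_n}\Big\{\frac{(\zeta_n-y)^2}{2\sigma_d^2\,n}+n^{\alpha}I_d\Big(\frac yn\Big)\Big\}.
\]
\end{theorem}

\begin{theorem}\label{thm5}
Assume $d=5$. If $\zeta_n\ge n^{5/7}$ and $\limsup\zeta_n/n<\gamma_5$, then
\[
-\log\bP\big(\ccp(\cR_n)\le-\zeta_n\big)\ \sim\ n^{1/3}I_5(\zeta_n/n).
\]
\end{theorem}

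The moderate deviations are governed by the behaviour of $I_d$ at the origin. Let $\alpha_*=2/3$ if $d=5$, and $\alpha_*=\alpha$ if $d\ge6$.

\begin{proposition}\label{rate}
The function $I_d$ is finite, continuous and strictly increasing on $[0,\gamma_d)$. As $x\downarrow0$, $I_d(x)\sim K_dx^{\alpha_*}$, with $K_d\in(0,\infty)$. For $d\ge6$ one has $K_d=\inf\{\cE(\phi):\cD(\phi)\ge1\}$. Moreover
\[
K_6=\frac1{\gamma_6}\sqrt{\frac{2\pi^3}{15}},\qquad
K_5=\inf\Big\{\cE(\phi):\|\phi\|_2\le1,\ \frac{5\gamma_5^2}{4\pi^2}\iint\frac{\phi^2(x)\phi^2(y)}{|x-y|^3}\,dx\,dy\ge1\Big\}.
\]
\end{proposition}

These three statements immediately give the following.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] For $d\ge5$ and $0<x<\gamma_d$,
\[
\lim_{n\to\infty}n^{-\alpha}\log\bP\big(\cp(\cR_n)\le(\gamma_d-x)n\big)=-I_d(x).
\]
\item[(ii)] For $d\ge6$ and $n^{(d-2)/d}\ll\zeta_n\ll n$,
\[
\lim_{n\to\infty}\zeta_n^{-\alpha}\log\bP\big(\ccp(\cR_n)\le-\zeta_n\big)=-K_d .
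\]
\item[(iii)] For $d\ge6$ and $x>0$,
\[
\lim_{n\to\infty}n^{-\frac{d-4}d}\log\bP\big(\ccp(\cR_n)\le-xn^{\frac{d-2}d}\big)=-\min_{0\le y\le x}\Big\{\frac{(x-y)^2}{2\sigma_d^2}+K_dy^\alpha\Big\}.
\]
\item[(iv)] For $d\ge6$ and $\sqrt n\ll\zeta_n\ll n^{(d-2)/d}$,
\[
\lim_{n\to\infty}\frac n{\zeta_n^2}\log\bP\big(\ccp(\cR_n)\le-\zeta_n\big)=-\frac1{2\sigma_d^2}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
In dimension five, the part $\zeta_n\ll n(\log n)^{-4}$ of Theorem \ref{thm5} is due to \cite{AP}, and $K_5$ is their constant in another notation. Together the two results cover all of $\sqrt n(\log n)^{3/4}\ll\zeta_n\le(\gamma_5-\eps)n$. We do not evaluate $K_d$ in closed form for $d\ge7$, and we do not treat the case $\zeta_n/n\to\gamma_d$.
\end{remark}

\paragraph{Our approach.}
We cut the path into blocks. The capacity is then a sum of independent terms minus a \emph{deficit}, which is due to the interaction between blocks. The idea of transferring the deviation to such an interaction, and of controlling each block conditionally on the past, comes from \cite{AS}. The dyadic decomposition that we use inside blocks goes back to Le Gall \cite{LG}.

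To obtain exact constants, we bound the deficit from both sides by the variational principle for capacity. For the upper bound we first prune the equilibrium measures of the blocks, which makes short-range interactions negligible. At longer range, only polylogarithmically many heavily visited cubes matter. Maurey's sampling argument \cite{Pi} then reduces the deficit to a maximum of additive functionals over a small deterministic family, and each of these is estimated by a principal eigenvalue. (Random sampling was used for folding estimates, in a different way, in \cite{ASb}.) All spatial scales are handled at once. This is needed for $d=6$, where the limiting variational problem is invariant under dilations.

\paragraph{Heuristics.}
An occupation density $\phi^2$ has Donsker--Varadhan cost $\cE(\phi)$. When this density is low, an independent walk sees the range as a killing potential $V=\gamma_d\phi^2$. The capacity should then be the scattering length of $V$ in the sense of Kac \cite{Kac}, that is
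\[
\inf_h\Big\{\cE(h)+\int V(1-h)^2\Big\}=\int V-\cD(\phi).
\]
Thus folding with profile $\phi$ lowers the capacity by $\cD(\phi)$. The rest of the deviation is supplied by Gaussian fluctuations, as for sums of variables with stretched exponential tails \cite{Na}. For $d=6$ and $\zeta\ll n$ the term $h^2$ can be neglected, and the problem reduces to the Sobolev inequality. That inequality plays a similar role for self-intersections in the critical dimension \cite{Ca}.

\paragraph{Organization.}
Section \ref{sec2} contains general estimates and the proof of Proposition \ref{rate}. In Section \ref{sec3} we separate the deficit from the Gaussian part. The upper bounds in Theorems \ref{thm6} and \ref{thm5} are proved in Section \ref{sec4}, and the lower bounds in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}
\subsection{Further notation}
We write $\gamma=\gamma_d$. Constants $c,C$ may depend on $d$ and on parameters fixed before $n\to\infty$. Measures on $\Z^d$ are identified with nonnegative functions, $|\mu|$ is the total mass of $\mu$, and $\ip fg=\sum_xf(x)g(x)$. We set $\Psi(t)=2t-t^2$ on $[0,1]$ and $\Psi(t)=1$ for $t\ge1$. This function is nondecreasing and $2$-Lipschitz.

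Let $P$ be the transition operator of the walk, $p_t=e^{-t(1-P)}$, and $G=\int_0^\infty p_t\,dt$ the Green function. Kernels act by convolution. For a symmetric transition kernel $\Pi$, put
\[
\cE_\Pi(f)=\ip f{(1-\Pi)f}=\tfrac12\sum_{x,y}\Pi(x,y)(f(x)-f(y))^2 .
\]
On $\Z^d$ we write $\cE$ for $\cE_P$. The Sobolev inequality $\|f\|_{2d/(d-2)}^2\le C\cE(f)$ holds both on $\Z^d$ and on $\R^d$.

A \emph{scale} is an element $s$ of $\{1,2,4,\dots\}$, and an \emph{$s$-cube} is a set $sz+\{0,\dots,s-1\}^d$ with $z\in\Z^d$. We use the standard bounds (see \cite{LL})
\[
p_t(x)\le Ct^{-d/2},\qquad G(x)\le C(1+|x|)^{2-d},\qquad G*G(x)\le C(1+|x|)^{4-d}.
\]

\subsection{On the capacity}
Recall that $Ge_A=1$ on $A$, that $e_A\le e_B$ on $B$ when $B\subset A$, and that capacity is monotone and subadditive. In particular, for an $s$-cube $Q$,
\begin{equation}\label{cube}
e_A(Q)\le\cp(A\cap Q)\le Cs^{d-2}.
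\end{equation}

\begin{lemma}\label{deficit}
Let $A_1,\dots,A_M$ be finite nonempty sets with union $A$. Put $e_j=e_{A_j}$ and $D=\sum_j\cp(A_j)-\cp(A)$, so that $D\ge0$.
\begin{enumerate}
\item[(i)] For all functions $\theta_j:\Z^d\to[0,1]$,
\[
D\le\sum_j\ip{e_j}{(1-\theta_j)^2}+\sum_{i\ne j}\ip{\theta_ie_i}{G(\theta_je_j)}.
\]
\item[(ii)] Let $h\ge0$ be finitely supported, $\tau\ge1$, and $u_j=\min_{A_j}p_\tau h$. Then
\[
D\ge\sum_j\cp(A_j)(2u_j-u_j^2)-\cE(h)-C\tau^{1-d/2}\sum_j\cp(A_j)^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $G$ is positive definite, $\cp(A)\ge2|\mu|-\ip\mu{G\mu}$ for every $\mu$ supported on $A$, with equality for $\mu=e_A$. Take $\mu=\sum_j\theta_je_j$. The inequality $2\theta_j(x)\theta_j(y)\le\theta_j(x)^2+\theta_j(y)^2$ gives $\ip{\theta_je_j}{G(\theta_je_j)}\le\ip{e_j}{\theta_j^2}$, and (i) follows.

For (ii), assign each point of $A$ to one set $A_j$ containing it. This writes $e_A=\sum_j\mu_j$ with $0\le\mu_j\le e_j$, and expanding gives
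\[
D=\sum_j\ip{e_j-\mu_j}{G(e_j-\mu_j)}+\sum_{i\ne j}\ip{\mu_i}{G\mu_j}.
\]
By positive definiteness, applied to $e_j-\mu_j-u_je_j$, the $j$th term of the first sum is at least $2u_j(\cp(A_j)-|\mu_j|)-u_j^2\cp(A_j)$. The kernel $G'=p_\tau Gp_\tau=\int_{2\tau}^\infty p_t\,dt$ is bounded pointwise by $G$ and by $C\tau^{1-d/2}$. So the second sum is at least $\ip{e_A}{G'e_A}-C\tau^{1-d/2}\sum_j\cp(A_j)^2$. Finally,
\[
\ip{e_A}{G'e_A}\ge2\ip{p_\tau e_A}h-\cE(h)\ge2\sum_ju_j|\mu_j|-\cE(h).\qedhere
\]
\end{proof}

\subsection{On additive functionals}
Let $V\ge0$ and $X=\sum_{k=0}^NV(S_k)$, and suppose that $\sup_x\bE_xX\le\kappa$. Ordering the times and using the Markov property gives the Kac--Khas'minskii bounds
\begin{equation}\label{kac}
\bE_xX^q\le q!\,\kappa^{q-1}\bE_xX\quad(q\ge1),\qquad \bE_xe^{X/(2\kappa)}\le2 .
\end{equation}
The next lemma is a non-asymptotic form of the Donsker--Varadhan upper bound.

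\begin{lemma}\label{DVup}
Let $(X_a)$ be a random walk on $\Z^d$ from $0$, with symmetric kernel $\Pi$ and steps of sup-norm at most $T$. For a bounded $W\ge0$ and an integer $m\ge1$, let
\[
F(\beta)=\sup\{\ip{f^2}W:\ \|f\|_2^2\le m,\ \cE_\Pi(f)\le\beta\}.
\]
Then for all $\beta>0$,
\[
\bP\Big(\sum_{a=0}^{m-1}W(X_a)>F(\beta)\Big)\le e\,(2Tm+1)^{d/2}e^{-\beta}.
\]
\end{lemma}
\begin{proof}
The map $\rho\mapsto\cE_\Pi(\sqrt\rho)$ is convex and $\cE_\Pi(|f|)\le\cE_\Pi(f)$. Hence the nondecreasing function $F$ is concave. Given $t>F(\beta)$, there is therefore $\lambda\in(0,\infty)$ such that $F(u)\le t+(u-\beta)/\lambda$ for all $u\ge0$. Put $\Lambda=(\lambda t-\beta)/m$. By homogeneity, $\lambda\ip{f^2}W-\cE_\Pi(f)\le\Lambda\|f\|_2^2$ for all $f$, that is,
\[
\ip f{\Pi f}\le\ip{f^2}{1+\Lambda-\lambda W}\le\ip{f^2}{e^{\Lambda-\lambda W}}.
\]
Taking $f$ to be a point mass shows that $\lambda W\le1+\Lambda$. The symmetric operator $e^{\lambda W/2}\Pi e^{\lambda W/2}$ has nonnegative entries, so the display bounds its norm by $e^\Lambda$. As the walk stays in $[-Tm,Tm]^d$,
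\[
\bE\exp\Big(\lambda\sum_{a<m}W(X_a)\Big)\le e^{1+\Lambda}(2Tm+1)^{d/2}e^{(m-1)\Lambda}.
\]
Apply Markov's inequality and let $t\downarrow F(\beta)$.
\end{proof}

\begin{lemma}\label{DVlow}
Let $V\in C_c(\R^d)$, let $\phi\in C_c^\infty(\R^d)$ with $\|\phi\|_2=1$, and let $\eps>0$. If $1\ll\rho\ll\sqrt n$, then
\[
\liminf_{n\to\infty}\frac{\rho^2}n\log\bP\Big(\frac1n\sum_{k<n}V(S_k/\rho)>\int\phi^2V-\eps\Big)\ge-\cE(\phi).
\]
\end{lemma}
\begin{proof}
Let $B$ be Brownian motion with generator $\frac1{2d}\Delta$, let $a=\int\phi^2V$, and let $O$ be an open ball containing $0$ and the support of $\phi$. The Donsker--Varadhan lower bound \cite{DV,Ga} states that, as $u\to\infty$,
\[
\bP_0\Big(\frac1u\int_0^uV(B_t)\,dt>a-\frac\eps4,\ B_{[0,u]}\subset O\Big)\ge e^{-u\cE(\phi)-o(u)}.
\]
Choose $\eta>0$ so that $V$ varies by less than $\eps/4$ over distance $\eta$. Translating the path, and using the last unit of time to return near $0$, we get
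\[
\inf_{|x|\le\eta}\bP_x\Big(\frac1u\int_0^uV(B_t)\,dt>a-\frac{3\eps}4,\ |B_u|<\eta\Big)\ge e^{-u\cE(\phi)-o(u)}.
\]
This event is open. By Donsker's theorem and compactness of the set of starting points, the same bound holds up to a factor $1/2$ for the rescaled walk run for $\lfloor u\rho^2\rfloor$ steps, when $u$ is fixed and $n$ is large. Iterate with the Markov property. The last, incomplete period is negligible since $\rho^2\ll n$. Let $n\to\infty$ and then $u\to\infty$.
\end{proof}

\subsection{On the rate function}
Define $J(y,m)=\inf\{\cE(\phi):\|\phi\|_2^2\le m,\ \cD(\phi)\ge y\}$. The map $\phi\mapsto a^{-1}\phi(\cdot/a)$ multiplies $\|\phi\|_2^2$ and $\cD(\phi)$ by $a^{d-2}$, and $\cE(\phi)$ by $a^{d-4}$. Hence
\begin{equation}\label{scal}
J(y,m)=m^\alpha I_d(y/m).
\end{equation}

\begin{proof}[Proof of Proposition \ref{rate}]
The H\"older and Sobolev inequalities give
\begin{equation}\label{hold}
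\int\phi^2h\le
\begin{cases}
\|\phi\|_{2d/(d-2)}^2\|h\|_{d/2}\le C\cE(\phi)\cE(h)^{2/(d-2)}&\text{if }d\ge6\text{ and }0\le h\le1,\\
\|\phi\|_{20/7}^2\|h\|_{10/3}\le C\|\phi\|_2^{1/2}\cE(\phi)^{3/4}\cE(h)^{1/2}&\text{if }d=5.
\end{cases}
\end{equation}
The first line uses $d/2\ge2d/(d-2)$. Optimizing over $\cE(h)$ yields $I_d(x)\ge cx^{\alpha_*}$.

Let $\phi_a=a^{d/2}\phi(a\,\cdot)$. Then $\|\phi_a\|_2=\|\phi\|_2$, $\cE(\phi_a)=a^2\cE(\phi)$, and
\begin{equation}\label{dil}
\cD(\phi_a)=\sup_{0\le h\le1}\Big\{\gamma\int\phi^2\Psi(h)-a^{2-d}\cE(h)\Big\}.
\end{equation}
Take $\phi$ compactly supported with $\|\phi\|_2=1$, take $h=1$ on its support, and let $a\to\infty$. This shows that $I_d<\infty$ on $[0,\gamma)$. By \eqref{scal}, $x^{-\alpha}I_d(x)=J(1,1/x)$ is nondecreasing in $x$, so $I_d$ is strictly increasing. For $d\ge6$ this quantity converges to $\inf\{\cE(\phi):\cD(\phi)\ge1\}$ as $x\downarrow0$.

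Let $x$ range over a compact subset of $(0,\gamma)$, and let $\phi$ and $h$ be nearly optimal for $I_d(x)$ and $\cD(\phi)$. Then $\cE(\phi)$ is bounded above and $\int\phi^2h$ is bounded below, so \eqref{hold} gives $\cE(h)\ge c$. By \eqref{dil}, $I_d(x+c(1-a^{2-d}))\le a^2I_d(x)$ for $a>1$ close to $1$. This proves continuity on $(0,\gamma)$.

Now let $d\in\{5,6\}$, so that $\alpha_*=2/(d-2)$, and set
\[
\cD_0(\phi)=\sup_{h\in H^1}\Big\{2\gamma\int\phi^2h-\cE(h)\Big\}=\gamma^2\sup_{h\ne0}\frac{(\int\phi^2h)^2}{\cE(h)} .
\]
One may restrict to nonnegative $h\in C_c^\infty$. We have $\cD\le\cD_0$ and $\cD_0(\phi_a)=a^{d-2}\cD_0(\phi)$. Using test functions $a^{d-2}h$ in \eqref{dil} shows that $a^{2-d}\cD(\phi_a)\to\cD_0(\phi)$ as $a\downarrow0$. Therefore
\begin{equation}\label{Kd}
\lim_{x\downarrow0}\frac{I_d(x)}{x^{\alpha_*}}=\inf_{0<\|\phi\|_2\le1}\frac{\cE(\phi)}{\cD_0(\phi)^{\alpha_*}} .
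\end{equation}
For $d=5$, the Green function of $-\frac1{10}\Delta$ is $\frac5{4\pi^2}|x|^{-3}$, which gives the stated value of $K_5$.

For $d=6$, the sharp Sobolev inequality \cite{Au,Ta} reads $\cE(f)\ge\mathsf s\|f\|_3^2$, with equality for $U=(1+|x|^2)^{-2}\in H^1(\R^6)$. Since $-\Delta U=24U^2$ and $\int U^3=\pi^3/60$, we have $\mathsf s^3=2\pi^3/15$. From $\int\phi^2h\le\|\phi\|_3^2\|h\|_3$ we get $\cD_0(\phi)\le\gamma^2\mathsf s^{-3}\cE(\phi)^2$, with equality for multiples of $U$. So $K_6=\mathsf s^{3/2}/\gamma$.
\end{proof}

In particular $I_d(x)/x^{\alpha_*}$ extends to a positive continuous function on $[0,\gamma)$. For each $\gamma'<\gamma$ we thus have, uniformly in $0<y\le\gamma'm$,
\begin{equation}\label{reg}
J(y,m)\asymp m^\alpha(y/m)^{\alpha_*},\qquad
\frac{J(y',m')}{J(y,m)}\to1\quad\text{as }\frac{y'}y\to1\text{ and }\frac{m'}m\to1 .
\end{equation}

\section{Transfer of the deviations to the deficit}\label{sec3}
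From now on $\zeta=\zeta_n$ satisfies the hypotheses of Theorem \ref{thm6} or \ref{thm5}, and $L=\log n$. Define a length $R$ and a speed $b$ by
\[
R=\zeta^{1/(d-2)},\quad b=R^{d-4}\quad(d\ge6),\qquad\qquad R=(n^2/\zeta)^{1/3},\quad b=n/R^2\quad(d=5).
\]
Both $R$ and $b$ exceed a positive power of $n$, and
\begin{equation}\label{rel}
\zeta=b^2R^{6-d},\qquad\zeta/b\ge\zeta^{2/(d-2)},\qquad J(\zeta,n)\asymp b .
\end{equation}
In dimension five we also have $\zeta^2/n=b^3$ and $R\le Cb^3$, the latter because $\zeta\ge n^{5/7}$. Put
\[
v=\min(b,\zeta^2/n),\qquad\Theta=\min_{0\le y\le\zeta}\Big\{\frac{(\zeta-y)^2}{2\sigma^2n}+J(y,n)\Big\},
\]
where $\sigma=\sigma_d$ if $d\ge6$, and $\sigma$ is any positive constant if $d=5$. By \eqref{reg}, $\Theta\asymp v\to\infty$, and $\Theta\sim J(\zeta,n)$ whenever $\zeta^2/n\gg b$. So both theorems assert that
\[
-\log\bP\big(\ccp(\cR_n)\le-\zeta\big)\sim\Theta .
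\]

Fix a large odd integer $T$. Removing fewer than $T$ steps changes the capacity by at most $T$, so we may assume that $n'=n/T$ is an integer. The sets $\cR[(a-1)T,aT]$, $1\le a\le n'$, are called \emph{cells}. Their capacities $\xi_a$ are i.i.d.\ and at most $T+1$. Let $\nu$ be the sum of the equilibrium measures of the cells, and put
\[
Z=\sum_a\overline{\xi_a},\qquad\varsigma_T^2=\operatorname{var}(\xi_1)/T>0.
\]
As $T\to\infty$, $\bE\xi_1/T\to\gamma$. If $d\ge6$, then $\varsigma_T\to\sigma_d$ by \eqref{var}.

Let $t_{k,j}=T\lfloor jn'2^{-k}\rfloor$ and $A_{k,j}=\cR[t_{k,j-1},t_{k,j}]$ for $1\le j\le2^k$. Let $k_1$ be the least integer with $2^{k_1}\ge n'$. At level $k_1$ each of these sets is a cell or a single point. At level $k\le k_1$ the time intervals have length at most $N_k=T2^{k_1-k}$, and $2^k\le2n/N_k$. Choose $k_0$ so that
\[
bL^{2d}\le M:=2^{k_0}<2bL^{2d}.
\]
The sets $A_j=A_{k_0,j}$ are called \emph{blocks}. Their time lengths lie in $[N/2,N]$, where $N=N_{k_0}\le2n/M$. Let $D$ be their deficit, as in Lemma \ref{deficit}, and set
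\[
\chi_{k,j}=\cp(A_{k+1,2j-1})+\cp(A_{k+1,2j})-\cp(A_{k,j}),\qquad Y=\sum_{k_0\le k<k_1}\sum_j\overline{\chi_{k,j}}.
\]
Telescoping gives $D=\sum_{k<k_0}\sum_j\chi_{k,j}$ and
\begin{equation}\label{dec}
\ccp(\cR_n)=Z-Y-D+\bE D .
\end{equation}

\begin{proposition}\label{Y}
One has $\bE D=o(\zeta)$. Given $\eta,A>0$, if $T$ is large enough, then $\bP(|Y|\ge\eta\zeta)\le e^{-Av}$ for all large $n$.
\end{proposition}
\begin{proof}
The constants $c,C$ in this proof do not depend on $T$. Seen from their common endpoint, the two halves of $A_{k,j}$ are the ranges of independent walks $S,\widetilde S$ with at most $N_k$ steps. Call the first range $B$. Lemma \ref{deficit}(i) with $\theta_1=\theta_2=1$ gives
\[
0\le\chi_{k,j}\le2\sum_{i\le N_k}Ge_B(\widetilde S_i).
\]
The mean of the right side is at most
\[
2\sum_{i,l\le N_k}\bE G(S_{i+l})\le C\sum_{i,l\le N_k}(1+i+l)^{1-d/2}\le Cm_k,
\]
where $m_k=\sqrt{N_k}$ if $d=5$ and $m_k=\log N_k$ if $d\ge6$. Hence $\bE D\le C\sqrt{nM}$ if $d=5$, and $\bE D\le CML$ if $d\ge6$. Both bounds are $o(\zeta)$.

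As in \cite{AS}, the bound \eqref{cube} controls the iterated potential:
\[
\|G*G*e_B\|_\infty\le C\sum_ss^{4-d}\min(s^{d-2},N_k)\le CN_k^{2/(d-2)}.
\]
Apply \eqref{kac} conditionally on $B$. For $|\lambda|\le cN_k^{-2/(d-2)}$ we obtain
\[
\log\bE e^{\lambda\overline{\chi_{k,j}}}\le\sum_{q\ge2}\frac{|\lambda|^q\,\bE\chi_{k,j}^q}{q!}\le C\lambda^2N_k^{2/(d-2)}m_k .
\]
For fixed $k$ the $\chi_{k,j}$ are independent. We combine the levels by H\"older's inequality with exponents $2(k_1-k)^2$, whose reciprocals sum to less than one. For $|\lambda|\le cL^{-2}N^{-2/(d-2)}$ this gives
\begin{equation}\label{mgf}
\log\bE e^{\lambda Y}\le C\lambda^2n\sum_{k_0\le k<k_1}(k_1-k)^2N_k^{\frac2{d-2}-1}m_k\le
\begin{cases}C\lambda^2nT^{-1/3}&\text{if }d\ge6,\\ C\lambda^2nL^2N^{1/6}&\text{if }d=5.\end{cases}
\end{equation}
We take $\lambda=\pm(A+2)v/(\eta\zeta)$, and first check that this is allowed. If $d\ge6$, then $v/\zeta=R^{-2}\min(1,R^d/n)$, so $(v/\zeta)^{(d-2)/2}N\le2R^{6-d}L^{-2d}$. If $d=5$, then $(v/\zeta)^{3/2}N\le2(R/b^3)^{1/2}L^{-10}$. In both cases $(v/\zeta)N^{2/(d-2)}=O(L^{-4})$, as required.

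If $d\ge6$, then $nv^2/\zeta^2\le v$, so the right side of \eqref{mgf} is at most $v$ when $T$ is large. If $d=5$, then $nv^2/\zeta^2=1/b$ and $N^{1/6}\le R^{1/3}\le Cb$, so it is $O(L^2)=o(v)$. Markov's inequality concludes the proof.
\end{proof}

\section{Upper Bounds}\label{sec4}
For a square summable $h:\Z^d\to[0,1]$, define
\[
\Delta_h=\ip\nu{\Psi(h)}-\cE(h).
\]
Let $\bP^\lambda$ be the law with density $e^{-\lambda Z}/\bE e^{-\lambda Z}$ with respect to $\bP$. The upper bounds rest on two propositions.

\begin{proposition}\label{net}
For large $n$ there is a deterministic family $\cH$ of square summable functions $h:\Z^d\to[0,1]$, containing $0$, with $\log|\cH|\le L^C$ and $\max_\cH\cE(h)\le L^C\zeta$, such that
\[
\bP\Big(D>\max_{h\in\cH}\Delta_h+C\zeta/L\Big)\le e^{-bL/3}.
\]
\end{proposition}

\begin{proposition}\label{single}
Fix $\eta\in(0,1)$. If $T$ is large enough, then for all large $n$, all $h\in\cH$, all $y\in[\eta\zeta,\zeta]$ and all $\lambda\in[0,1/L]$,
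\[
\bP^\lambda(\Delta_h\ge y)\le\exp\big(-(1-\eta)J(y,n)\big).
\]
\end{proposition}

We first deduce the upper bounds from these statements.

\begin{proof}[Proof of Theorems \ref{thm6} and \ref{thm5}: the upper bounds]
Fix $A$ with $\Theta\le Av$, and a small $\eta$ with $1/\eta$ an integer. Choose $T$ so that Propositions \ref{Y} and \ref{single} apply, and so that $\varsigma_T^2\le(1+\eta)\sigma^2$ if $d\ge6$. If $d=5$, take $\sigma=\varsigma_T$. Put $\Delta=\max_\cH\Delta_h\ge0$.

By \eqref{dec}, outside an event of probability at most $2e^{-Av}$, the inequality $\ccp(\cR_n)\le-\zeta$ implies $\Delta-Z\ge(1-2\eta)\zeta$. Round $\min(\Delta,\zeta)$ down to a multiple $y$ of $\eta\zeta$, and set $z=((1-3\eta)\zeta-y)_+$. Then $\Delta\ge y$, and $Z\le-z$ if $z>0$. There are $1+1/\eta$ possible values of $y$, so it suffices to bound the probability of this last event for each of them.

Let $z'=\min\big(z,(2A\varsigma_T^2nv)^{1/2}\big)$ and $\lambda=z'/(\varsigma_T^2n)$. Then $\lambda\le1/L$ for large $n$, and $\log\bE e^{-\lambda Z}=(1+o(1))\lambda^2\varsigma_T^2n/2$ because the $\xi_a$ are bounded and i.i.d. The probability in question is at most
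\[
e^{-\lambda z'}\,\bE[e^{-\lambda Z}]\;\bP^\lambda(\Delta\ge y)\le\exp\Big(-(1-2\eta)\Big[\frac{z'^2}{2\varsigma_T^2n}+J(y,n)\Big]\Big).
\]
For $y>0$ we used Proposition \ref{single} and a union bound, noting that $J(y,n)\ge cb\gg\log|\cH|$.

If $z'<z$, the bracket is at least $Av\ge\Theta$. Otherwise put $y'=\min(\zeta,y/(1-3\eta))$, so that $\zeta-y'\le z/(1-3\eta)$. Using $y'$ in the definition of $\Theta$, together with \eqref{reg}, shows that the bracket is at least $(1-\eps(\eta))\Theta$, where $\eps(\eta)\to0$ as $\eta\to0$. This proves the upper bounds.
\end{proof}

\subsection{Basic estimates}
Set
\[
r=RL^{-d^2},\qquad\delta=L^{-4d^3}.
\]
A scale $s$ is \emph{small} if $s\le r$, and \emph{large} if $r<s\le n$. Let $\ell=\sum_{k=0}^n\delta_{S_k}$ be the occupation measure. An $s$-cube $Q$ is \emph{heavy} if $\ell(Q)>\delta bs^2$. Let $H_s$ be the union of the heavy $s$-cubes.

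\begin{lemma}\label{apriori}
With probability at least $1-e^{-bL/2}$, one has $\ell(Q)\le L^2bs^2$ for every scale $s$ and every $s$-cube $Q$, and $\ell(H_s)\le L^{C_0}bs^2$ for every $s\le n$. Here $C_0$ depends only on $d$.
\end{lemma}
\begin{proof}
For a finite set $\Lambda$, the H\"older and Sobolev inequalities give $\ip{f^2}{\one_\Lambda}\le C|\Lambda|^{2/d}\cE(f)$. So by Lemma \ref{DVup},
\[
\bP\big(\ell(\Lambda)>CbL|\Lambda|^{2/d}\big)\le Cn^{d/2}e^{-bL}.
\]
Apply this to all unions of $m$ distinct $s$-cubes meeting $[-n,n]^d$, for $s\le n$ and $m\in\{1,m_0\}$, where $m_0=\lceil L^4\delta^{-2}\rceil$. There are at most $\exp(L^C)$ such sets. The case $m=1$ gives the first assertion, which is trivial for $s>n$. A union of $m_0$ heavy cubes would have mass more than $m_0\delta bs^2\ge L^2m_0^{2/d}bs^2$. Hence there are fewer than $m_0$ heavy cubes at each scale, and the second assertion follows.
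\end{proof}

Write $G=\sum_sG_s$, with $G_1=\int_0^1p_t\,dt$ and $G_s=\int_{s^2/4}^{s^2}p_t\,dt$ for $s\ge2$. Each $G_s$ is nonnegative and positive definite. Splitting time in half and using the $(d+1)$st moment of the walk gives
\[
G_s(x)\le C\,\Gamma_s(x),\qquad\text{where}\quad\Gamma_s(x)=s^{2-d}(1+|x|/s)^{-d-1}.
\]

\begin{lemma}\label{pot}
Let $\pi$ be a measure with $\pi(Q')\le2L^2bs'^2$ for every scale $s'$ and every $s'$-cube $Q'$. Suppose that, for one scale $s$, all $s$-cubes satisfy $\pi(Q)\le\omega bs^2$. Then
\[
\|\Gamma_s*\pi\|_\infty\le C\omega bs^{4-d},\qquad\|G*\Gamma_s*\pi\|_\infty\le CL^2\omega^\alpha bs^{6-d}.
\]
\end{lemma}
\begin{proof}
The first bound follows by summing over $s$-cubes. For the second, note that $G*\Gamma_s(x)\le Cs^2(s+|x|)^{2-d}$, and that a ball of radius $us$, $u\ge1$, has mass at most $Cbs^2\min(\omega u^d,L^2u^2)$. So the norm is at most
\[
Cbs^{6-d}\sum_{u=1,2,4,\dots}\min(\omega u^2,L^2u^{4-d}).
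\]
Split this sum at $u=\omega^{-1/(d-2)}$.
\end{proof}

\subsection{Reduction to a small family of test functions}
\begin{proof}[Proof of Proposition \ref{net}]
Let $e_j$ be the equilibrium measure of the block $A_j$, and $\ell_j$ the occupation measure of its closed time interval. Then
\[
e_j\le\ell_j,\qquad\sum_j\ell_j\le2\ell,\qquad\sum_je_j\le\nu,
\]
the last inequality because each block is a union of cells. A subscript $<j$ denotes a sum over the indices $i<j$.

\medskip\noindent\emph{Step 1: pruning.}
Define measures $\mu_j$ recursively. Let $F_j$ be the union, over small scales $s$, of the $s$-cubes $Q$ with $\mu_{<j}(Q)>s^{d-2}$. Put $\mu_j=e_j\one_{F_j^c}$, and $\mu=\sum_j\mu_j$. Considering the last $j$ with $\mu_j(Q)>0$, and using \eqref{cube}, we see that
\begin{equation}\label{pruned}
\mu(Q)\le Cs^{d-2}\qquad\text{for every $s$-cube $Q$ with $s$ small}.
\end{equation}
For large $s$, let $\pi_{s,j}$ be the restriction of $\ell_{<j}$ to those $s$-cubes to which it gives mass at most $2\delta bs^2$. Define
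\[
V_j=\sum_{s\text{ small}}\Gamma_s*\mu_{<j}+\sum_{s\text{ large}}\Gamma_s*\pi_{s,j},\qquad\Xi=\sum_j\ip{\ell_j}{V_j}.
\]
The function $V_j$ is determined by the path up to the start of block $j$. Let $\Xi'$ be the same quantity as $\Xi$ for the time-reversed path, with the blocks in reverse order. We claim that, for every $\theta:\Z^d\to[0,1]$,
\begin{equation}\label{step1}
D\le\Phi(\theta)+C(\Xi+\Xi'+1),
\end{equation}
where
\[
\Phi(\theta)=\ip\mu{(1-\theta)^2}+\sum_{s\text{ large}}\|\theta\mu\one_{H_s}\|_s^2,\qquad\|g\|_s^2=\ip g{G_sg}.
\]
To see this, use Lemma \ref{deficit}(i) with $\theta_j=\theta\one_{F_j^c}$. The first sum there equals $\ip\mu{(1-\theta)^2}+\sum_je_j(F_j)$. Since $V_j\ge c$ on $F_j$, we have $\sum_je_j(F_j)\le C\Xi$.

In the second sum, write $G=\sum_sG_s$. The small scales contribute at most $C\Xi$. The scales $s>n$ contribute at most $Cn^2n^{2-d}\le C$. A large scale contributes at most
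\[
\|\theta\mu\one_{H_s}\|_s^2+2\sum_{i\ne j}\ip{\ell_i\one_{H_s^c}}{G_s\ell_j}.
\]
Since $\ell_{<j}\one_{H_s^c}\le\pi_{s,j}$, the terms with $i<j$, summed over large $s$, are at most $C\Xi$. Likewise those with $i>j$ are at most $C\Xi'$. This proves \eqref{step1}.

\medskip\noindent\emph{Step 2: the remainder.}
Call $j$ \emph{regular} if $\ell_{<j}(Q)\le2L^2bs^2$ for all $s$ and all $s$-cubes $Q$. This too is decided before block $j$ starts. We show that for regular $j$,
\begin{equation}\label{kappa}
\sup_x\bE_x\sum_{k=0}^NV_j(S_k)\le\kappa:=CL^{-2d-1}\zeta/b,
\end{equation}
where $V_j$ is held fixed in the expectation. We apply Lemma \ref{pot} to each term of $V_j$, recalling that $\zeta/b=bR^{6-d}$.

Let $s$ be small. If $d\ge6$, then \eqref{pruned} allows $\omega=C(s/R)^{d-4}$, which gives the bound $CL^2R^2(s/R)^{4/(d-2)}$. If $d=5$, the choice $\omega=2L^2$ gives $CL^3bs$. In either case, the sum over small scales is at most
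\[
CL^3(r/R)^{4/d}\,\zeta/b=CL^{3-4d}\,\zeta/b .
\]

Let $s$ be large, and take $\omega=2\delta$. If $d\ge6$, or if $d=5$ and $s\le R$, we get $CL^2\delta^{1/3}bs^{6-d}\le CL^2\delta^{1/3}(R/r)^d\zeta/b$. If $d=5$ and $s>R$, the first bound of the lemma and $N\le R^2$ give $CN\delta b/s\le C\delta\zeta/b$. There are at most $CL$ large scales, so together they contribute at most $CL^{3-d^3/3}\zeta/b$. This proves \eqref{kappa}.

Let $\widehat\Xi$ be the part of the sum $\Xi$ over regular $j$, and define $\widehat\Xi'$ similarly. By \eqref{kac} and the Markov property, $\bE_x\exp(\widehat\Xi/(2\kappa))\le2^M$ for every starting point $x$. Hence $\bP_x(\widehat\Xi>4\kappa M)\le e^{-M}$. The same holds for the reversed partition of time. Summing over the value of $S_n$ and reversing the path, we get
\[
\bP(\widehat\Xi'>4\kappa M)\le(2n+1)^de^{-M}.
\]
On the event of Lemma \ref{apriori}, every index is regular in both time directions. Also $\kappa M\le C\zeta/L$. So with probability at least $1-e^{-bL/3}$, that event holds and
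\begin{equation}\label{step2}
D\le\min_\theta\Phi(\theta)+C\zeta/L .
\end{equation}
We work on this event for the rest of the proof.

\medskip\noindent\emph{Step 3: duality.}
Let $\theta$ minimize $\Phi$. This is a finite-dimensional problem, since only the values of $\theta$ on the support of $\mu$ matter. With sums now running over large scales, put
\[
g_s=\theta\mu\one_{H_s},\qquad h_*=\sum_s\one_{H_s}G_sg_s .
\]
The derivative of $\Phi$ with respect to $\theta(x)$ is $2\mu(x)(\theta(x)-1+h_*(x))$. Hence $\theta=(1-h_*)_+$ on the support of $\mu$. There we have $(1-\theta)^2+2\theta h_*=\Psi(h_*)$. Since $\sum_s\|g_s\|_s^2=\ip\mu{\theta h_*}$, it follows that
\begin{equation}\label{step3}
\min\Phi=\ip\mu{\Psi(h_*)}-\sum_s\|g_s\|_s^2 .
\end{equation}

\medskip\noindent\emph{Step 4: sampling.}
We have $|g_s|\le\mu(H_s)\le w_s$, where $w_s=2\min(L^{C_0}bs^2,n+1)$ is deterministic. For every large $s$,
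\begin{equation}\label{ws}
w_s^2G_s(0)\le L^{C_1}\zeta .
\end{equation}
Indeed, if $d\ge6$ then $b^2s^{6-d}\le\zeta(R/r)^{d-6}$, and if $d=5$ then $\min(b^2s,n^2s^{-3})\le\zeta$.

Let $q=\lceil L^{2C_1+4}\rceil$. Let $\mathcal N_s$ be the set of measures $\frac{w_s}q(\delta_{x_1}+\dots+\delta_{x_l})$ with $0\le l\le q$ and $x_i\in[-n,n]^d\cap\Z^d$. Take $q$ independent random measures, each equal to $w_s\delta_x$ with probability $g_s(x)/w_s$, and to $0$ with the remaining probability. Their average belongs to $\mathcal N_s$ and has mean $g_s$. Its variance in the Hilbert norm $\|\cdot\|_s$ is at most $w_s^2G_s(0)/q$. So some $g_s'\in\mathcal N_s$ satisfies
\[
\|g_s-g_s'\|_s\le w_s\sqrt{G_s(0)/q}.
\]
By Cauchy--Schwarz, $\|G_s(g_s-g_s')\|_\infty\le w_sG_s(0)/\sqrt q$. Together with \eqref{ws}, this gives
\[
\ip{\mu\one_{H_s}}{|G_s(g_s-g_s')|}+\big|\|g_s\|_s^2-\|g_s'\|_s^2\big|\le\frac{3w_s^2G_s(0)}{\sqrt q}\le\frac{3\zeta}{L^2}.
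\]
Put $u=\sum_sG_sg_s'$ and $h=\min(u,1)$. Since $\Psi$ is Lipschitz and nondecreasing, and $\mu\le\nu$, \eqref{step3} yields
\[
\min\Phi\le\ip\nu{\Psi(h)}-\sum_s\|g_s'\|_s^2+C\zeta/L .
\]
Let $f=(1-P)u$. By Cauchy--Schwarz, and since $\sum_s\|f\|_s^2\le\ip f{Gf}=\cE(u)$,
\[
\cE(u)=\sum_s\ip f{G_sg_s'}\le\cE(u)^{1/2}\Big(\sum_s\|g_s'\|_s^2\Big)^{1/2}.
\]
Thus $\cE(h)\le\cE(u)\le\sum_s\|g_s'\|_s^2$, and so $\min\Phi\le\Delta_h+C\zeta/L$.

Let $\cH$ consist of the functions $\min(1,\sum_sG_sg_s')$ for all choices of $g_s'\in\mathcal N_s$. Then $\log|\cH|\le CqL^2$. The last bound on $\cE(h)$ holds for each of them, so $\cE(h)\le CL^{C_1+1}\zeta$ by \eqref{ws}. In view of \eqref{step2}, the proof is complete.
\end{proof}

\subsection{The cost of a single test function}
For $h:\Z^d\to[0,1]$, set $W_h(x)=\max\{\Psi(h(x')):\|x'-x\|_\infty\le T\}$. The next lemma passes to the continuum without any smoothness assumption on $h$.

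\begin{lemma}\label{cont}
Let $T$ be odd and $\eps\in(0,1)$. Let $f,h\in\ell^2(\Z^d)$ with $0\le h\le1$ and $\cE_{P^T}(f)\le T\beta$. There are $\phi,\widetilde h\in H^1(\R^d)$ with $\|\phi\|_2\le\|f\|_2$, $\cE(\phi)\le\beta$, $0\le\widetilde h\le1$ and $\cE(\widetilde h)\le\cE(h)$, such that
\[
\ip{f^2}{W_h}\le(1+\eps)\int\phi^2\Psi(\widetilde h)+C_{T,\eps}\,\beta\,\big(1+\cE(h)^{2/d}\big).
\]
\end{lemma}
\begin{proof}
As $T$ is odd, the polynomial $\frac{1-x^T}{T(1-x)}$ is positive on $[-1,1]$, and it equals $1$ at $x=1$. So on $[-1,1]$ it is bounded below by a positive constant, and also by $(\frac{1+x}2)^{2K}$ for some integer $K=K(T)$. Put $f_1=(\frac{1+P}2)^Kf$. The spectral theorem gives
\[
\|f_1\|_2\le\|f\|_2,\qquad\cE(f_1)\le\beta,\qquad\|f-f_1\|_2^2\le C\cE(f)\le C\beta .
\]
Let $\phi$ and $\widetilde h$ be the multilinear interpolations of $f_1$ and $h$. On each unit cube, the interpolation is a convex combination of vertex values, and its partial derivatives are convex combinations of edge differences. By Jensen's inequality, interpolation increases neither the $L^2$ norm nor $\cE$.

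Extend $f$ and $W_h$ to $\R^d$ as step functions, through $x\mapsto\lfloor x\rfloor$. Then $\int(f-\phi)^2\le C\beta$, whence
\[
\ip{f^2}{W_h}\le(1+\eps)\int\phi^2W_h+C\beta .
\]
The function $\omega=(W_h-\Psi(\widetilde h))_+$ is at most $1$. It is also at most twice the sum of the absolute differences of $h$ across the edges within sup-distance $T+1$. Hence $\int\omega^{d/2}\le\int\omega^2\le C\cE(h)$. Finally, by the H\"older and Sobolev inequalities,
\[
\int\phi^2\omega\le C\cE(\phi)\|\omega\|_{d/2}\le C\beta\,\cE(h)^{2/d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{single}]
Let $\eps>0$ be small, and take $T$ with $\bE\xi_1<(1+\eps)\gamma T$. Under $\bP^\lambda$ the increments of the successive cells are i.i.d., with a density relative to $\bP$ that tends to $1$ uniformly as $n\to\infty$. So for large $n$ we have $\bE^\lambda\xi_1\le(1+\eps)\gamma T$, and $X_a=S_{aT}$ is a random walk whose kernel satisfies $\Pi\ge(1-\eps)P^T$ entrywise. This kernel is symmetric, because capacity is invariant under $x\mapsto-x$. In particular $\cE_\Pi\ge(1-\eps)\cE_{P^T}$.

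Write $W=W_h$. Then $\ip\nu{\Psi(h)}\le\sum_a\xi_aW(X_{a-1})$. Let $u=\eps/(T+1)$. Since $e^t\le1+(1+\eps)t$ on $[0,\eps]$, and $\xi_a$ is independent of the preceding cells,
\[
\bE^\lambda\exp\Big(u\sum_a\big(\xi_a-(1+\eps)^2\gamma T\big)W(X_{a-1})\Big)\le1 .
\]
Thus, outside an event of $\bP^\lambda$-probability $e^{-bL}$,
\[
\ip\nu{\Psi(h)}\le(1+\eps)^2\gamma T\sum_{a=0}^{n'-1}W(X_a)+bL/u .
\]
Let $\beta=(1-\eta/2)J(y,n)$, which is of order $b$. We apply Lemma \ref{DVup} with $m=n'$, and multiply $f$ by $\sqrt T$. Outside an event of probability $Cn^{d/2}e^{-\beta}$,
\[
T\sum_{a=0}^{n'-1}W(X_a)\le\sup\Big\{\ip{f^2}W:\ \|f\|_2^2\le n,\ \cE_{P^T}(f)\le\frac{T\beta}{1-\eps}\Big\}.
\]
Now use Lemma \ref{cont}, and multiply the resulting function $\phi$ by $(1+\eps)^{3/2}$. The error terms are at most $L^Cb\zeta^{2/d}$, which is $o(\zeta)$ by \eqref{rel}. So outside the two exceptional events,
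\[
\Delta_h\le\sup\Big\{\cD(\phi):\ \|\phi\|_2^2\le(1+\eps)^3n,\ \cE(\phi)\le\frac{(1+\eps)^3}{1-\eps}\,\beta\Big\}+o(\zeta).
\]
By \eqref{reg}, if $\eps$ is small enough in terms of $\eta$, then
\[
\frac{(1+\eps)^3}{1-\eps}\,\beta<J\big((1-\eps)y,(1+\eps)^3n\big).
\]
The supremum is then at most $(1-\eps)y$, and so $\Delta_h<y$ for large $n$. We conclude that $\bP^\lambda(\Delta_h\ge y)\le e^{-bL}+Cn^{d/2}e^{-\beta}$, which implies the proposition.
\end{proof}

\section{Lower Bounds}\label{sec5}
We treat folding and Gaussian fluctuations separately, and then combine them.

\begin{proposition}\label{fold}
Assume either that $d=5$, or that $d\ge6$ and $\liminf\zeta/n>0$. Then
\[
\log\bP\big(\ccp(\cR_n)\le-\zeta\big)\ge-(1+o(1))J(\zeta,n).
\]
\end{proposition}
\begin{proof}
Passing to a subsequence, we may assume that $\zeta/n\to x\in[0,\gamma)$. Put $\rho=n^{1/(d-2)}$ if $x>0$, and $\rho=R$ if $x=0$, in which case $d=5$. Let $t=n\rho^{2-d}$. Thus $t=1$ in the first case, and $t=\zeta/n\to0$ in the second. Write $t_\infty$ for the limit of $t$. In both cases $n/\rho^2\asymp b=v$ and $\zeta\asymp tn$.

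Fix $\eta>0$. There are $\phi,h_0\in C_c^\infty(\R^d)$, with $\|\phi\|_2=1$, $h_0\ge0$ and $t_\infty h_0\le1$, such that $V=2h_0-t_\infty h_0^2$ satisfies
\begin{equation}\label{choice}
\gamma\int\phi^2V-\cE(h_0)>\lim\frac\zeta{tn},\qquad\text{and}\qquad\frac n{\rho^2}\cE(\phi)\le(1+\eta)J(\zeta,n)\ \text{ for large }n.
\end{equation}
For $x>0$ this follows from the continuity of $I_d$ and the density of smooth functions. For $x=0$ it follows from \eqref{Kd}, after dilating $\phi$ so that $\cD_0(\phi)$ is slightly larger than $1$. In either case, missing $L^2$ mass can be added as a wide bump with disjoint support and arbitrarily small energy.

Let $\eps>0$. Call a block \emph{good} if its diameter is at most $\rho/L$ and its capacity is at least $\gamma-\eps$ times its time length. We have $N\to\infty$ and $N\le C\rho^2L^{-2d}$, so each block is good with probability tending to one. These events are independent. Therefore all but $\eps M$ blocks are good, outside an event of probability $e^{-cM}$.

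Apply Lemma \ref{deficit}(ii) with $h=t\,h_0(\cdot/\rho)$ and $\tau=\rho^2/L$. Then $\cE(h)=(1+o(1))\,tn\,\cE(h_0)$, and the last term in that lemma is at most $CL^dtN=o(tn)$. All $u_j$ lie in $[0,1]$. If block $j$ is good, then $u_j=t\,h_0(S_k/\rho)+o(t)$, uniformly over the times $k$ of that block. So when all but $\eps M$ blocks are good, and $n$ is large,
\[
D\ge tn\Big(\frac\gamma n\sum_{k<n}V(S_k/\rho)-\cE(h_0)-C\eps\Big),
\]
where $C$ depends only on $d$ and $h_0$. By \eqref{choice} and Lemma \ref{DVlow}, for $\eps$ small enough and $n$ large,
\[
\bP\big(D\ge(1+3\eps)\zeta\big)\ge e^{-(1+2\eta)J(\zeta,n)}-e^{-cM}.
\]
By \eqref{dec} and $\bE D=o(\zeta)$, this event implies $\ccp(\cR_n)\le-\zeta$, unless $|Y|\ge\eps\zeta$ or $Z\ge\eps\zeta$. Proposition \ref{Y} gives $\bP(|Y|\ge\eps\zeta)\le e^{-Ab}$ with $A$ as large as we wish, provided $T$ is large. Hoeffding's inequality gives $\bP(Z\ge\eps\zeta)\le e^{-c\zeta^2/n}$. Since $M\gg b$ and $\zeta^2/n\gg b$, all these error terms are negligible.
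\end{proof}

\begin{proposition}\label{gauss}
Assume $d\ge6$ and $\zeta^2/n=O(b)$. Then
\[
\log\bP\big(\ccp(\cR_n)\le-\zeta\big)\ge-(1+o(1))\frac{\zeta^2}{2\sigma_d^2n}.
\]
\end{proposition}
\begin{proof}
Here $\sqrt n\ll\zeta\ll n$ and $v\asymp\zeta^2/n$. Since $D\ge0$, \eqref{dec} shows that for $\eta>0$ and large $n$,
\[
\bP\big(\ccp(\cR_n)\le-\zeta\big)\ge\bP\big(Z\le-(1+2\eta)\zeta\big)-\bP(|Y|\ge\eta\zeta).
\]
By the moderate deviation principle for bounded i.i.d.\ variables \cite[Theorem 3.7.1]{DZ}, the logarithm of the first term is equivalent to $-(1+2\eta)^2\zeta^2/(2\varsigma_T^2n)$. By Proposition \ref{Y}, the second term is negligible when $T$ is large. Let $T\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm6} and \ref{thm5}: the lower bounds]
In the setting of Proposition \ref{fold} we have $\Theta\sim J(\zeta,n)$, so the lower bound holds. Passing to subsequences, it remains to treat $d\ge6$ and $\zeta=o(n)$.

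Let $y$ attain the minimum defining $\Theta$, and let $z=\zeta-y$. Fix a small $\eta>0$. Put $y'=(1+\eta)y$ if $y\ge\eta\zeta/4$, and $y'=0$ otherwise. Define $z'$ from $z$ in the same way. Then $y'+z'\ge(1+\eta/2)\zeta$. We may assume that each of $y'$ and $z'$ is either always zero or always positive.

Choose $x\in(0,\gamma)$ with $I_d(x)\le(1+\eta)K_dx^\alpha$, and let $n_1=\lceil y'/x\rceil=o(n)$. By subadditivity, and the bound on the mean cross-term in the proof of Proposition \ref{Y},
\[
\ccp(\cR_n)\le\ccp(\cR_{n_1})+\ccp(\cR[n_1,n])+CL .
\]
The two random terms on the right are independent.

If $y'>0$, Proposition \ref{fold} applied at time $n_1$ gives
\[
\log\bP\big(\ccp(\cR_{n_1})\le-y'\big)\ge-(1+o(1))n_1^\alpha I_d(x)\ge-(1+3\eta)J(y,n),
\]
because $J(y,n)\ge K_dy^\alpha$. If $y'=0$, this probability is one.

If $z'>0$, then $\zeta^2/n\le C\Theta=O(b)$, and Proposition \ref{gauss} gives
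\[
\log\bP\big(\ccp(\cR[n_1,n])\le-z'+\eta\zeta/4\big)\ge-(1+3\eta)\frac{z^2}{2\sigma_d^2n}.
\]
If $z'=0$, this probability tends to one, by \eqref{var} and Chebyshev's inequality.

On the intersection of the two events, $\ccp(\cR_n)\le-(1+\eta/4)\zeta+CL\le-\zeta$. Hence
\[
\log\bP\big(\ccp(\cR_n)\le-\zeta\big)\ge-(1+3\eta)\Theta-o(1).
\]
Letting $\eta\to0$ finishes the proof.
\end{proof}

\end{document}
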